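\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{notat}{Notation}

\newcommand\z{\mathbb{Z}}
\newcommand\q{\mathbb{Q}}
\newcommand\ql{\mathbb{Q}_l}
\newcommand\fp{\mathbb{F}_p}
\newcommand\pl{\mathbb{P}^1}
\newcommand\dd{\mathbb{D}}
\newcommand\dmc{DM_c}
\newcommand\ee{\mathcal{E}}
\newcommand\nn{\mathcal{N}}
\newcommand\cc{\mathcal{C}}
\newcommand\ff{\mathcal{F}}
\newcommand\kk{\mathcal{K}}
\newcommand\one{\mathbf{1}}
\newcommand\wchow{w_{Chow}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\map{map}
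\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\spe{Spec}
\DeclareMathOperator\co{Cone}
\newcommand\ihom{\underline{\Hom}}

\begin{document}

\title{Mixed motivic sheaves over $\z$ (with weights) exist\\ if pure motives over finite fields do}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We deduce the existence of a theory of mixed motivic sheaves on all schemes of finite type over $\z$ from Grothendieck's standard conjectures over finite fields alone. The theory is $\q$-linear. It has the six operations, a perverse $t$-structure, a transversal weight structure, and exact $l$-adic realizations for all $l$. In particular, mixed motivic sheaves have weight filtrations with semisimple factors and satisfy the decomposition theorem, also in mixed characteristic. We assume nothing in characteristic $0$, and nothing on rational equivalence or on higher Chow groups.

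Our categories are obtained from those of relative Voevodsky motives by a canonical truncation of the unit object over $\spe\z$. They coincide with Voevodsky's categories exactly when the latter have motivic $t$-structures over the prime fields.
\end{abstract}

\tableofcontents

\section*{Introduction}

According to Beilinson (\S5.10 of \cite{beih}), each scheme $S$ should carry a $\q$-linear abelian category $MM(S)$ of mixed motivic sheaves. These sheaves should have weights, be stable under Grothendieck's operations, and realize to perverse $l$-adic sheaves for all $l$ at once. Over a finite field one expects to recover Grothendieck's pure motives, whose basic properties are the subject of the standard conjectures. Our aim is to show that this smallest case suffices to build such a theory over all of $\spe\z$.

Our starting point is Bondarko's paper \cite{bon}. He considers the category $\dmc(S)$ of constructible Beilinson motives, and proves that it has a motivic $t$-structure provided that this is so over all universal domains. The known way to obtain that hypothesis combines the standard conjectures over these fields with Murre's conjectures and a Beilinson--Soul\'e type vanishing (\S4.1 of ibid.). Moreover, weights are constructed in ibid.\ only for certain schemes over a field. Already $\spe\z_{(p)}$ is left open (Remark 3.4.2(2) and Conjecture 2.5.3 of ibid.).

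We use only the following hypothesis.

\medskip
\noindent{\bf (SC)} {\it For all primes $p\ne l$, the standard conjectures of Lefschetz type and of Hodge type hold for the $l$-adic cohomology of smooth projective varieties over $\overline{\mathbb{F}}_p$.}

\begin{main}
There are $\q$-linear triangulated tensor categories $D(S)$, for $S$ separated and of finite type over $\z$, that possess the six operations. The $l$-adic realizations factor as
$$\dmc(S)\xrightarrow{\ \rho\ }D(S)\xrightarrow{\ R_l\ }D^b_c(S[1/l],\ql),$$
and both functors commute with the six operations. If (SC) holds, then the following statements are valid.

1. $D(S)$ has a bounded $t$-structure for which every $R_l$ is perverse $t$-exact. Objects of its heart $MM(S)$ have finite length, and morphism groups in $MM(S)$ are finite-dimensional over $\q$. If $l$ is invertible on $S$, then $R_l$ is faithful on $MM(S)$.

2. $D(S)$ has a bounded weight structure that is transversal to this $t$-structure, and $\rho$ is weight-exact. Thus objects of $MM(S)$ have functorial weight filtrations with semisimple factors. Proper direct images of simple objects are sums of shifted simple objects.

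3. For a point $x\in S$ the corresponding category $MM(x)$ is Tannakian over $\q$. Its simple objects are the simple summands of the $H^i(X)(n)$, for $X/x$ smooth and projective. If $x$ is closed, then $MM(x)$ is Grothendieck's category of pure motives. Simple objects of $MM(S)$ correspond to pairs $(x,L)$, where $L$ is simple in $MM(x)$.

4. $\rho$ is an equivalence for all $S$ if and only if the motivic $t$-structure exists on $\dmc(k)$ for every prime field $k$.
\end{main}

Parts 1--4 are conditional, and we do not construct a $t$-structure on $\dmc(S)$ itself. That is, we do not prove the further prediction of Beilinson that extensions of motivic sheaves compute higher Chow groups. The theorem separates this prediction from the rest of the picture. By part 4, if the hypothesis of \cite{bon} holds as well, then our $MM(S)$ is the category considered there, and we obtain weights for it in mixed characteristic.

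Let us describe the earlier work. Over fields of characteristic $0$ there is an unconditional theory, based on Nori's ideas and due to Ivorra--Morel, Terenzi, and Tubach (\cite{im}, \cite{ter}, \cite{tub}). It owes its rational structure to the Betti realization, which is missing at the closed points of an arithmetic scheme. Corti and Hanamura \cite{ch} derive a theory of pure sheaves on complex varieties from the standard conjectures. Morel \cite{mor} treats weights for $l$-adic sheaves over number fields, where finitely many primes may be discarded. Over number rings, the existence of mixed motives is an axiom in \cite{sch}. For the present state of purity questions in mixed characteristic see \cite{hz} and \cite{ek}.

The proof has three steps. First we define $D(S)$ through modules over an algebra $\nn$, the image of the unit in $l$-adic cohomology. Modules over algebras in $\Ind\dmc$ are a familiar tool (\cite{cd}, \cite{drew}, \cite{tub}). We work in $\Ind(\dmc^{op})$ instead, since there all six operations descend for an arbitrary algebra. Next we construct the $t$-structure over fields, by means of the basic lemma of Beilinson and Nori and of Cramer's rule. Hard Lefschetz is used here as in \cite{beir}, and the passage from fields to schemes is Bondarko's gluing argument. Finally we prove that simple objects are pure at the primes of bad reduction. For this we use an exact transform, similar to Katz's middle convolution \cite{katz}, which reduces the question to the weight--monodromy conjecture. The latter follows from (SC) by a theorem of M.~Saito \cite{sai}.

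In \S\ref{sprel} we collect the facts that we need on motives and on (SC). In \S\ref{scon} we construct $D(S)$; this is unconditional. \S\ref{sts} treats the $t$-structure, and \S\ref{sw} treats weights. In \S\ref{ssup} we compare $D(S)$ with $\dmc(S)$, and deduce from (SC) Conjecture 2.5.3 of \cite{bon} for schemes of finite type over $\z[1/l]$.

\begin{notat}
We put $B=\spe\z$. A {\it scheme} is separated and of finite type over $B$, with structure morphism $\pi$. A {\it point} is a point of a scheme, identified with the spectrum of its residue field. We write $\delta(x)$ for the dimension of the closure of $x$. When $l$ occurs together with a field, it is a prime distinct from the characteristic. For a variety $g:X\to x$ we put $h(X)=g_*\q$.

Our triangulated categories are stable $\infty$-categories, and $\map$ denotes mapping spectra. We index $t$-structures and spectra cohomologically. For weight structures we follow \S1 of \cite{bon}, so that $[1]$ raises weights by one. Frobenius means geometric Frobenius.

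(SC) is assumed everywhere except in \S\ref{smot} and \S\ref{scon}.
\end{notat}

\section{Preliminaries on motives and the standard conjectures}\label{sprel}

In \S\ref{smot} we list the properties of $\dmc$ that we use. In \S\ref{ssc} we draw consequences from (SC). In \S\ref{scell} we approximate motives over a field by motives with a single cohomology group.

\subsection{Beilinson motives and their realizations}\label{smot}

\begin{pr}\label{pmot}
1. The $\dmc(S)$ are idempotent complete symmetric monoidal categories with the six operations and localization triangles. The functor $\dd=\ihom(-,\pi^!\q(1)[2])$ is an involution exchanging $*$ and $!$. On a regular scheme of pure dimension $d$, the object $\pi^!\q(1)[2]$ is locally isomorphic to $\q(d)[2d]$.

2. For a point $x$, the category $\dmc(x)$ is the colimit of the $\dmc(U)$ over the dense open $U\subset\overline{\{x\}}$. As a thick subcategory it is generated by the $h(X)(n)$ with $X/x$ smooth and projective. Hence it is rigid.

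3. There are symmetric monoidal functors $R_l:\dmc(S)\to D^b_c(S[1/l],\ql)$ commuting with the six operations. Their targets have perverse $t$-structures, defined pointwise by means of $\delta$, whose hearts consist of objects of finite length.

4. $\dmc(S)$ has a bounded weight structure $\wchow$. Its heart consists of the retracts of sums of the $f_*\q(n)[2n]$, for $f:X\to S$ projective and $X$ regular. Over a point the heart is the category of Chow motives.
\end{pr}
\begin{proof}
See \cite{cd} and \S\S2.2--2.4 of \cite{bon}. For assertion 3 see \S7.2 of \cite{cde} and \cite{gab}, and see \S2.1 of \cite{rs} for the $\infty$-categorical form. In assertion 2 an imperfect field causes no trouble: a smooth projective variety over its perfect closure has a Frobenius twist defined over the field itself, and the two have isomorphic motives.
\end{proof}

For $M\in\dmc(x)$ we write $H_l(M)$ for the geometric stalk of $R_lM$, and $H^i_l(M)$ for its cohomology. By assertion 2, $M$ extends over some dense open $U\subset\overline{\{x\}}$ to an object of the thick subcategory generated by the $g_*\q(n)$, with $g$ smooth and projective. We call such an extension a {\it lisse model}. Its realizations have lisse cohomology sheaves for all $l$ simultaneously. Morphisms extend to lisse models as well.

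\subsection{What we use from (SC)}\label{ssc}

For $X$ smooth and projective of pure dimension $d$, with an ample class $\lambda$, and for $i\le d$, the {\it Lefschetz form} on the primitive part of $H^i(X)$ is $(a,b)\mapsto\int_Xab\lambda^{d-i}$.

\begin{pr}\label{psc}
Let $k$ be a finite field.

1. Homological and numerical equivalence agree over $k$. Thus the category $Mot(k)$ of numerical motives is semisimple and graded by weights, and every $H_l$ is an exact faithful functor on it.

2. The Lefschetz form is non-degenerate on the realization of any submotive of a primitive part of $h(X)$.

3. Let $X$ be smooth and projective over a finite extension of $\q_p$, with inertia group $I$, and let $l\ne p$. Then the Frobenius eigenvalues on $H^i(\overline X,\ql)^I$ have weights $\le i$.
\end{pr}
\begin{proof}
1. See \S3 of \cite{kl} and \cite{ja}.

2. The radical of the restricted form is a submotive. Let $e$ be a projector onto it, and $e'$ the adjoint of $e$. Then $e'e=0$. By Theorem 3.11 of \cite{kl}, (SC) gives $\operatorname{Tr}(e'e)>0$ unless $e=0$.

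3. By Theorem 0.4 of \cite{sai}, the weight--monodromy conjecture holds for a projective semistable scheme if the standard conjectures hold for the strata of its special fibre and their products. By de Jong's alterations it then holds for $X$. The inertia invariants lie in the kernel of the monodromy operator, and hence in the $0$-th step of the monodromy filtration.
\end{proof}

\begin{lem}\label{lmu}
For a finite field $k$ there is an additive functor $\mu:\dmc(k)\to Mot(k)$ with $H_l\circ\mu\cong H^0_l$ for all $l$. It sends $h(X)[i]$ to the $i$-th K\"unneth component of $X$, for $X$ smooth and projective.
\end{lem}
\begin{proof}
Take the weight complex of $M$ (see \cite{bws}), and view it as a complex in $Mot(k)$. Let $M^{a,b}$ be the weight $b$ part of its $a$-th cohomology. The weight spectral sequence converging to $H^*_l(M)$ has $E_2^{ab}=H_l(M^{a,b})$, functorially in $M$. This term has Frobenius weight $b$. So the sequence degenerates at $E_2$, and Frobenius splits the filtration on its abutment. Put $\mu(M)=\bigoplus_aM^{a,-a}$.
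\end{proof}

\begin{coro}\label{cspec}
Let $x$ be any point. All the morphisms below are in $\dmc(x)$.

1. The rank of $H^i_l(f)$ does not depend on $l$.

2. Let $a,b:M\to\q$ satisfy $H^0_l(a)\ne0$ and $H^0_l(b)=c\,H^0_l(a)$ with $c\in\ql$. Then $c\in\q$.

3. Let $X/x$ be smooth and projective. For $f:M\to N$ and $g:h(X)[i]\to N$, let $V$ be the preimage under $H^0_l(g)$ of the image of $H^0_l(f)$. If $V$ consists of primitive classes, then the Lefschetz form is non-degenerate on $V$.
\end{coro}
\begin{proof}
Choose lisse models of the data, and restrict them to a closed point whose characteristic differs from the one or two primes in question. This changes none of the linear algebra, so we may assume that $x$ is closed. Now apply Lemma \ref{lmu}. The rank of $H^0_l(f)$ is the dimension of the image of $\mu(f)$. In assertion 2 the morphism $\mu(a)$ has a section $s$, and $c=\mu(b)s\in\q$. In assertion 3 the space $V$ is the realization of a submotive, so Proposition \ref{psc}(2) applies.
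\end{proof}

\subsection{Good motives}\label{scell}

Let $\dmc(x)^{\le0}$ (resp.\ $\dmc(x)^{\ge0}$) be the class of those $M$ with $H^i_l(M)=0$ for $i>0$ (resp.\ for $i<0$). These classes do not depend on $l$, by Corollary \ref{cspec}(1). They are not known to form a $t$-structure. We call $M$ {\it good} if it lies in both. Good motives are closed under duals and tensor products.

\begin{lem}\label{lcell}
Let $M\in\dmc(x)$.

1. We have $M\oplus M[1]\cong h(X_\bullet)(n)$, where $X_\bullet$ is a bounded chain complex of affine varieties whose differentials are matrices of $\q$-linear combinations of morphisms.

2. If $M\in\dmc(x)^{\le0}$, then there is a morphism $E\to M$ that is surjective on $H^0_l$, with $E$ good.

3. There is a morphism $M\to N$ that is injective on $H^0_l$, with $N\in\dmc(x)^{\le0}$.
\end{lem}
\begin{proof}
1. Beilinson motives form a direct factor of the rational stable $\mathbb{A}^1$-derived category. Compact objects of the latter are twists of compact effective ones (\S\S5.3 and 16.2 of \cite{cd}). The effective category is the localization of complexes of presheaves on smooth affine varieties at a set of compact objects (see \cite{ahw}). By the theorem of Thomason and Neeman \cite{nee}, the sum of a compact effective object and its shift comes from a bounded complex of sums of representable presheaves. Apply this to a twist of $M^\vee[-1]$ and dualize.

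2, 3. We use the basic lemma (Lemma 3.3 of \cite{beid}; see also \S5.2 of \cite{gk}). Applied repeatedly, it gives the following. If $X$ is affine over an algebraically closed field, and $Z\subset X$ is closed of dimension $\le r$, then there is a closed $Y\supset Z$ of dimension $\le r$ with $H^i(X,Y;\ql)=0$ for $i\le r$. For $r<0$ we take $Y=\emptyset$.

Over an algebraic closure of $x$ we choose such subsets $Y_a\subset X_a$ for $r=-a-1$, by descending induction on $a$. We require $Y_a$ to contain the images of $Y_{a+1}$ under the finitely many morphisms that occur in the differential. We get a morphism of complexes $Y_\bullet\to X_\bullet$, defined over a finite extension $e:x'\to x$. Let
$$F\to\widetilde M\to G$$
be the triangle obtained from $h(X_\bullet)(n)\to h(Y_\bullet)(n)$ by applying $e_*$. Then $\widetilde M=e_*e^*(M\oplus M[1])$, and $M$ is a retract of it.

The motive $G$ is built from the $h(Y_a)[-a]$. So it lies in degrees $\le-1$, by Artin vanishing. The motive $F$ is built from the $h(X_a,Y_a)[-a]$, so it lies in degrees $\ge0$. If $M\in\dmc(x)^{\le0}$, then the same holds for $\widetilde M$. In this case $F$ is good, and $F\to\widetilde M\to M$ is surjective on $H^0_l$. For assertion 3, apply the construction to $M[1]$ and take $N=G[-1]$.
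\end{proof}

\section{The categories $D(S)$}\label{scon}

In \S\ref{salg} we define the algebra $\nn$ and the categories $D(S)$. In \S\ref{ssix} we transport the six operations to them.

\subsection{Truncating the unit}\label{salg}

For a scheme or a point $S$ put $\ee(S)=\Ind(\dmc(S)^{op})$. This is the category of exact functors from $\dmc(S)$ to spectra. It is compactly generated by the $y_M=\map(M,-)$, and $\map(y_M,F)=F(M)$. It is symmetric monoidal, with $y_M\otimes y_N=y_{M\otimes N}$ and unit $\one=y_\q$. For $F\in\ee(B)$ and a scheme $S$ we have
\begin{equation}\label{ef}
(\pi^*F\otimes y_M)(N)=F(\pi_*\ihom(M,N)).
\end{equation}
Indeed, for $F=y_C$ this is adjunction, and both sides preserve colimits in $F$.

Call $M\in\dmc(B)$ {\it coconnective} if, for every $l$, the complex $R_lM$ has no cohomology sheaves in negative degrees. We endow $\ee(B)$ with the $t$-structure whose part $\ee(B)^{\le0}$ is generated by the $y_M$ with $M$ coconnective (Proposition 1.4.4.11 of \cite{lur}). Thus $F\in\ee(B)^{\ge0}$ if and only if $F(M)$ lies in degrees $\ge0$ for all coconnective $M$.

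The class $\ee(B)^{\le0}$ contains $\one$ and is closed under tensor products. Hence the heart is an abelian tensor category, and commutative algebras in the heart are commutative algebras in $\ee(B)$.

The realization extends to a symmetric monoidal functor $\ee(B)\to\Ind(D^b_c(B[1/l],\ql)^{op})$. Its right adjoint sends the unit to the commutative algebra
$$\Gamma_l:M\mapsto R\Gamma(B[1/l],R_lM).$$
The product $\Gamma=\prod_l\Gamma_l$ lies in $\ee(B)^{\ge0}$. So $H^0\Gamma$ is an algebra mapping to $\Gamma$.

\begin{defi}
1. $\nn$ is the image of $H^0\one\to H^0\Gamma$ in the heart of $\ee(B)$. It is a commutative algebra with a morphism to $\Gamma$.

2. For a scheme or a point $S$, the category $D(S)$ is the opposite of the category of compact $\pi^*\nn$-modules in $\ee(S)$. We put $\rho M=\pi^*\nn\otimes y_M$.
\end{defi}

The functor $\rho:\dmc(S)\to D(S)$ is symmetric monoidal, and its image generates $D(S)$ as a thick subcategory. The morphism $\nn\to\Gamma_l$ is adjoint to an augmentation of the algebra $R_l\nn$. Extension of scalars along it gives symmetric monoidal functors $R_l:D(S)\to D^b_c(S[1/l],\ql)$ with $R_l\rho=R_l$.

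\begin{lem}\label{ln}
1. The fibre of $\one\to\nn$ lies in $\ee(B)^{\le0}$.

2. Let $M,N\in\dmc(S)$, and suppose that $\pi_*\ihom(M,N)$ is coconnective. Then $\Hom(\rho M,\rho N)\to\prod_l\Hom(R_lM,R_lN)$ is injective.
\end{lem}
\begin{proof}
1. Both objects lie in $\ee(B)^{\le0}$, and the morphism is surjective on $H^0$.

2. By (\ref{ef}), this is the map $H^0(\nn(C))\to H^0(\Gamma(C))$ for $C=\pi_*\ihom(M,N)$. The cone of $\nn\to\Gamma$ lies in $\ee(B)^{\ge0}$, so its value at $C$ has no $H^{-1}$.
\end{proof}

\subsection{The six operations}\label{ssix}

\begin{pr}\label{psix}
1. The categories $D(S)$ have the properties listed in Proposition \ref{pmot}(1). The functors $\rho$ and $R_l$ commute with the six operations.

2. $D(x)$ is the colimit of the $D(U)$ over the dense open $U\subset\overline{\{x\}}$. It is rigid, and its objects and morphisms have lisse models.

3. For $x\in S$ let $x^*$ (resp.\ $x^!$) be the $*$-restriction (resp.\ the $!$-restriction) to $\overline{\{x\}}$, followed by the passage to $x$. If $\Hom(x^*M,x^!N)=0$ for all $x\in S$, then $\Hom(M,N)=0$.
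\end{pr}
\begin{proof}
1. Let $u:\dmc(X)\to\dmc(Y)$ be an exact $\dmc(B)$-linear functor with a right adjoint $v$. It induces an $\ee(B)$-linear functor $\ee(X)\to\ee(Y)$, and hence a functor $u:D(X)\to D(Y)$ with $u\rho=\rho u$. The counit $uvN\to N$ gives a morphism
$$(\pi^*F\otimes y_M)(vN)\to(\pi^*F\otimes y_{uM})(N),$$
natural in $F\in\ee(B)$. For $F=y_C$ it is invertible, by linearity and adjunction. So it is invertible for every $F$.

Taking $F=\nn$, we find that $\rho vN$ represents $\map(u-,\rho N)$ on the image of $\rho$, and hence on $D(X)$. The objects $N'\in D(Y)$ for which $\map(u-,N')$ is representable form a thick subcategory. Thus $u$ has a right adjoint $v$ on $D(Y)$, and $\rho v\cong v\rho$.

We apply this to $f^*$, to $f_!$ (which is linear by the projection formula), and to $M\otimes-$. We obtain $f_*$, $f^!$, and $\ihom(\rho M,-)$. By thickness, $\ihom(M',-)$ exists for every $M'\in D(S)$. The functors $R_l$ commute with $f^*$, $f_!$, and $\otimes$ by construction.

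The remaining claims are base change, the projection formulas, purity, localization, biduality, and the compatibility of $R_l$ with the right adjoints. Each says that a natural transformation of exact functors is invertible. It is so on the image of $\rho$, and hence everywhere.

2. The formation of compact modules commutes with filtered colimits of categories. The rest holds for the generators $\rho h(X)(n)$.

3. Let $\phi:M\to N$. It vanishes at a generic point of $S$, and hence on a non-empty open subscheme. If $i$ is the embedding of the complement, then $\phi$ comes from $\Hom(i^*M,i^!N)$. This group is zero by Noetherian induction.
\end{proof}

\section{The motivic $t$-structure}\label{sts}

In \S\ref{sfaith} we show that over a point the realization is exact and faithful on a certain large abelian category. In \S\ref{spoint} we deduce the structure of $D(x)$. In \S\ref{sglue} we glue.

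\subsection{Exactness and faithfulness of the realization}\label{sfaith}

Fix a point $x$. Since $\dmc(x)$ is rigid, duality identifies $\ee(x)$ with $DM(x)=\Ind\dmc(x)$. We keep the name $\nn$ for the pullback of $\nn$, and let $\cc$ be the category of $\nn$-modules in $DM(x)$. Dualizing once more, we identify $D(x)$ with the compact objects of $\cc$, so that $\rho M=M\otimes\nn$. We extend $H_l$ to $\cc$ by colimits.

Consider the $t$-structure on $DM(x)$ generated by $\dmc(x)^{\le0}$. The latter class is closed under cones and extensions. Therefore any morphism from a compact object to an object of $DM(x)^{\le0}$ factors through an object of $\dmc(x)^{\le0}$. By Lemma \ref{ln}(1), the fibre $\mathcal I$ of $\q\to\nn$ lies in $DM(x)^{\le0}$, and so does $\nn$.

We give $\cc$ the $t$-structure generated by $\rho(\dmc(x)^{\le0})$, and write $\cc^0$ for its heart. The forgetful functor $\cc\to DM(x)$ is $t$-exact and conservative. The functor $H_l$ and the tensor product are right $t$-exact.

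Call a morphism of good motives a {\it cover} if it is surjective on $H^0_l$.

\begin{lem}\label{lgen}
1. Let $M\in\dmc(x)^{\le0}$ and $N\in\dmc(x)^{\ge0}$. A morphism $\rho M\to\rho N$ that is killed by all the $H^0_l$ is zero. Hence $\rho N\in\cc^{\ge0}$. In particular, $\rho$ sends good motives to $\cc^0$, and objects of $D(x)$ are bounded.

2. For $Y\in\cc^{\le0}$, the object $H^0Y$ is the sum of the images of the morphisms $\rho E\to Y$ with $E$ good.

3. $\rho$ sends covers to epimorphisms. For good $E,E_0$ and any $\phi:\rho E\to\rho E_0$, there are a cover $g:E'\to E$ and a morphism $f:E'\to E_0$ with $\phi\circ\rho g=\rho f$.
\end{lem}
\begin{proof}
1. Extend the morphism to lisse models over an irreducible $U$. The complexes $R_l\ihom(M,N)$ have lisse cohomology, concentrated in degrees $\ge0$. So $\pi_*\ihom(M,N)$ is coconnective, and $\Hom(R_lM,R_lN)$ embeds in $\Hom(H^0_lM,H^0_lN)$ whenever $U[1/l]$ is non-empty. Now apply Lemma \ref{ln}(2). Replacing $M$ by $M[i]$ for $i>0$, we get $\rho N\in\cc^{\ge0}$.

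2. In $DM(x)$ the object $Y$ is a filtered colimit of objects $M_\alpha\in\dmc(x)^{\le0}$. The resulting morphism $\bigoplus\rho M_\alpha\to Y$ is surjective on $H^0$, as one sees after forgetting the module structure. It remains to apply Lemma \ref{lcell}(2) to each $M_\alpha$.

3. The cone of a cover lies in $\dmc(x)^{\le-1}$, which gives the first claim. View $\phi$ as a morphism $E\to E_0\otimes\nn$. The obstruction to lifting it to $E_0$ is a morphism $E\to E_0\otimes\mathcal I[1]$. It factors through some $Q\in\dmc(x)^{\le-1}$. Apply Lemma \ref{lcell}(2) to the fibre of $E\to Q$.
\end{proof}

Thus for good $E_0$, any subobject of $\rho E_0$ is a sum of images of morphisms $\rho f$, where $f:E\to E_0$ and $E$ is good.

\begin{pr}\label{pfaith}
For $A\in\cc^0$ the complex $H_lA$ is concentrated in degree $0$. The functor $H_l$ is exact and faithful on $\cc^0$.
\end{pr}
\begin{proof}
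{\it Step 1: kernels.} Let $f:E_1\to E_0$ be a morphism of good motives, and let $r$ be the rank of $H_l(f)$. Put $T=E_1^{\otimes r}\otimes(E_0^\vee)^{\otimes r}$. Define $\Delta:T\to\q$ and $\kappa:T\otimes E_1\to E_1$ by
\begin{align*}
\Delta(v_1,\dots,v_r,\phi_1,\dots,\phi_r)&=\det(\phi_i(fv_j)),\\
\kappa(v_1,\dots,v_r,\phi_1,\dots,\phi_r,v_0)&=\sum_\sigma\operatorname{sgn}(\sigma)\,\phi_1(fv_{\sigma(1)})\cdots\phi_r(fv_{\sigma(r)})\,v_{\sigma(0)},
\end{align*}
where $\sigma$ runs through the permutations of $\{0,\dots,r\}$. These formulas make sense in any rigid tensor category.

By the choice of $r$, the morphism $\Delta$ is a cover, and $H_l(f\kappa)=0$ for all $l$. Hence $\rho(f\kappa)=0$, by Lemma \ref{lgen}(1). The terms with $\sigma(0)=0$ add up to $\Delta\otimes\operatorname{id}$, and all the other terms factor through $\operatorname{id}_T\otimes f$. So on $\rho T\otimes\ker(\rho f)$ the morphism $\rho\kappa$ equals $\rho\Delta\otimes\operatorname{id}$, whose image is $\ker(\rho f)$. Therefore the sequence
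$$\rho(T\otimes E_1)\xrightarrow{\rho\kappa}\rho E_1\xrightarrow{\rho f}\rho E_0$$
is exact in $\cc^0$. Its realization is exact for the same reason.

{\it Step 2: exactness.} By iterating Step 1, we resolve the cokernel $A$ of $\rho f$ by objects $\rho E_i$, with $E_i$ good, so that $H_l(E_\bullet)$ is exact except at $E_0$. Since $H_l$ is right $t$-exact, $H_lA$ is concentrated in degree $0$. By Lemma \ref{lgen}(2,3), every object of $\cc^0$ is a filtered colimit of such cokernels. This proves the first claim and exactness.

{\it Step 3: faithfulness.} Let $H_lA=0$. Let $Z$ be the kernel of a morphism $\rho E_0\to A$, with $E_0$ good. By exactness $H_lZ=H_lE_0$. So $Z$ contains the image of $\rho f$ for some cover $f$, and hence $Z=\rho E_0$. By Lemma \ref{lgen}(2) we get $A=0$.
\end{proof}

\subsection{Mixed motives over a point}\label{spoint}

For $X/x$ smooth and projective put $H^i(X)=H^i(\rho h(X))\in\cc^0$. We give a non-zero subquotient of $H^i(X)(n)$ the {\it weight} $i-2n$. This is well defined by the Weil conjectures.

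\begin{theo}\label{tpoint}
1. The $t$-structure of $\cc$ restricts to a bounded one on $D(x)$. Every $H_l$ is $t$-exact and conservative on $D(x)$. The objects $H^i(X)(n)$ are semisimple, and each simple object of the heart $MM(x)$ is a summand of one of them.

2. $MM(x)$ is a Tannakian category with $\End(\q)=\q$.

3. Every object of $MM(x)$ has a finite increasing filtration $W$ whose $j$-th factor is semisimple of weight $j$.

4. Let $A,A_1\in MM(x)$ have constituents of weights $\le a$ and $\ge b$, respectively. Then $\Hom(A,A_1[i])=0$ for $i>a-b$.

5. If $x$ is closed, then $MM(x)\cong Mot(x)$, compatibly with all the $H_l$.
\end{theo}
\begin{proof}
1. Fix $l$, and let $\mathcal M\subset\cc^0$ be the Serre subcategory of objects with finite-dimensional realization. Its objects have finite length and are quotients of objects $\rho E$ with $E$ good. It contains the cohomology of every object of $D(x)$.

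By Proposition \ref{pfaith} and \cite{weil}, hard Lefschetz holds for the $H^i(X)$. So they have Lefschetz decompositions, and Deligne's criterion \cite{del} gives $\rho h(X)\cong\bigoplus H^i(X)[-i]$. Hence $H^i(X)\in D(x)$.

Let $P\subset H^i(X)$ be the primitive part, and let $A\subset P$ be a subobject. Choose $g:h(X)[i]\to N$ as in Lemma \ref{lcell}(3), and $E_0\to N$ as in Lemma \ref{lcell}(2). The preimage in $\rho E_0$ of $g(A)\subset H^0\rho N$ is the image of some $\rho f$. Thus $H_lA$ is of the form considered in Corollary \ref{cspec}(3), and the Lefschetz form is non-degenerate on it.

This form comes from a morphism $P\otimes P\to\q(-i)$. Choose an epimorphism $\rho E\to A$ with $E$ good, and let $A^\perp$ be the kernel of the induced morphism $P\to\rho E^\vee(-i)$. Then $A\oplus A^\perp\to P$ is invertible, since its realization is. So $P$ is semisimple, and hence so are all the $H^i(X)(n)$.

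A simple object of $\mathcal M$ is a quotient of some $\rho E$. By Proposition \ref{pmot}(2) it is a subquotient of some $H^i(X)(n)$, and so a summand. Hence $\mathcal M\subset D(x)$, and the assertion follows with $MM(x)=\mathcal M$.

2. The realization shows that $MM(x)$ is closed under tensor products and duals. Let $c\in\End(\q)$. By Lemma \ref{lgen}(3) we have $c\circ\rho a=\rho b$ for a cover $a$ of $\q$. By Corollary \ref{cspec}(2) the number $H_l(c)$ is rational. So $c\in\q$, by faithfulness.

3. Filtrations of this kind pass to quotients, so it suffices to treat $H^0\rho M$ for $M\in\dmc(x)$. Choose a tower of $\wchow$-truncations $w_{\le j}M\to M$, and take the images of the $H^0\rho(w_{\le j}M)$. The $j$-th factor is a subquotient of $H^j\rho Q$ for a Chow motive $Q$. It is semisimple of weight $j$ by assertion 1.

4. We use induction on $i$; the case $i\le0$ is clear. Let $i\ge1$ and $e:A\to A_1[i]$. Lemma \ref{lgen}(2), applied to the fibre of $e$, gives an epimorphism $A'\to A$ in $MM(x)$ that kills $e$. Replace $A'$ by a minimal subobject that surjects onto $A$. Then $A'=W_aA'$.

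The kernel $A''$ of $A'\to A$ lies in every maximal subobject of $A'$. Since $A'/W_{a-1}A'$ is semisimple, we get $A''\subset W_{a-1}A'$. Now $e$ comes from $\Hom(A'',A_1[i-1])$, which is zero by induction.

5. The functor $Q\mapsto\bigoplus_iH^i\rho Q$ on Chow motives kills exactly the homologically trivial morphisms. So it induces a faithful functor $\theta:Mot(x)\to MM(x)$. Argue as in assertion 1 and apply Lemma \ref{lmu}: any subobject of $\theta(Q)$ has the same realization as a submotive of $Q$. Applied to graphs, this shows that $\theta$ is full. So its image contains all the semisimple objects.

By Lemma \ref{lcell}(1), any object of $MM(x)$ is a quotient of some $H^0\rho h(X_\bullet)(n)$. The Frobenius endomorphism of $X_\bullet$ acts on the latter. Its minimal polynomials on the distinct factors of $W$ are coprime, so $W$ splits. Thus $MM(x)$ is semisimple.
\end{proof}

\subsection{Gluing}\label{sglue}

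Let $D(S)^{\le0}$ consist of those $M$ with $x^*M\in D(x)^{\le-\delta(x)}$ for all $x\in S$. Let $D(S)^{\ge0}$ consist of those $M$ with $x^!M\in D(x)^{\ge-\delta(x)}$ for all $x\in S$. By Theorem \ref{tpoint}(1), it is equivalent to ask that all the $R_lM$ lie in perverse degrees $\le0$, resp.\ $\ge0$. Any two primes $l$ suffice for this, and one suffices if it is invertible on $S$.

\begin{theo}\label{tglue}
1. These classes form a bounded $t$-structure, and part 1 of the Main Theorem holds for it.

2. Let $x\in S$, and let $L\in MM(x)$ be simple. Up to isomorphism there is a unique simple object $IC(x,L)\in MM(S)$ with support $\overline{\{x\}}$ and with $x^*IC(x,L)\cong L[\delta(x)]$. Every simple object is of this form.
\end{theo}
\begin{proof}
We follow \S3.2 of \cite{bon}. Orthogonality is given by Proposition \ref{psix}(3).

To decompose $M\in D(S)$ we use Noetherian induction; we may assume that $S$ is reduced. Let $x$ be a generic point. Extend the truncation triangle of $x^*M$ in degree $-\delta(x)$ to a triangle $M'\to j^*M\to M''$ of lisse models, over a regular open $j:U\to S$. The realizations show that $M'\in D(U)^{\le0}$ and $M''\in D(U)^{\ge1}$.

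Let $i$ be the embedding of the complement, where the $t$-structure is already known. Let $Y$ be the fibre of $M\to j_*M''$, and let $A$ be the fibre of $Y\to i_*\tau^{\ge1}i^*Y$. Let $A_1$ be the cone of $A\to M$. As in Theorem 1.4.10 of \cite{bbd}, we have
$$j^*A=M',\quad i^*A=\tau^{\le0}i^*Y,\quad j^*A_1=M'',\quad i^!A_1=\tau^{\ge1}i^*Y.$$
So $A\to M\to A_1$ is a $t$-decomposition.

For $l\ne l'$ the functors $R_l$ and $R_{l'}$ are $t$-exact and jointly conservative. This gives boundedness and finite length. If $l$ is invertible on $S$, then $R_l$ alone is conservative, and so it is faithful on the heart.

By Proposition 1.4.26 of \cite{bbd}, a simple object $A$ has an irreducible support $\overline{\{x\}}$, and is the intermediate extension of its restriction to any dense open part of the support. Short exact sequences in $MM(x)$ have lisse models, so $L=x^*A[-\delta(x)]$ is simple. By Proposition \ref{psix}(2), the pair $(x,L)$ determines $A$, and $\End(A)=\End(L)$. Conversely, for a simple $L$, exactly one constituent of a lisse model of $L[\delta(x)]$ is non-zero at $x$. Its intermediate extension is $IC(x,L)$.

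Finally, $\End(L)$ is finite-dimensional by Theorem \ref{tpoint}(2). Hence so are all the morphism groups in $MM(S)$.
\end{proof}

\section{Weights}\label{sw}

In \S\ref{sphi} we define pointwise weights and introduce our transform. In \S\ref{spur} we prove that simple objects are pure. In \S\ref{sws} we obtain the weight structure.

\subsection{Pointwise weights and an exact transform}\label{sphi}

\begin{defi}
An object $M\in D(S)$ {\it has weights $\le w$} if, for all $x\in S$ and $i\in\z$, the constituents of $H^i(x^*M)$ have weights $\le w+i$. It {\it has weights $\ge w$} if $\dd M$ has weights $\le-w$.
\end{defi}

The weights of an object of $MM(x)$ are the Frobenius weights at the closed points of a sufficiently small lisse model. So the first condition can be checked at closed points, on any $l$-adic stalks. By the main theorem of \cite{weil}, it is preserved by $f_!$ as well as by $f^*$.

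We have $x^*\dd M=(x^!M)^\vee(\delta(x))[2\delta(x)]$. So the second condition says that the constituents of $H^i(x^!M)$ have weights $\ge w+i$.

Now fix $m\ge3$, and work over $\z[1/m]$. Let $T_1\subset\mathbb{A}^m$ be the scheme of tuples $(a_1,\dots,a_m)$ of distinct points. Let $c:C\to\pl\times T_1$ be the cyclic cover given by
$$y^m=\prod_k(z_1-a_kz_0).$$
Write $\alpha$ and $\beta$ for the projections of $\pl\times T_1$ to $\pl$ and to $T_1$. The morphism $\beta c$ is proper. The morphism $\alpha c$ is smooth of relative dimension $m$. Indeed, $c$ is \'etale where $y\ne0$. Where $y=0$, exactly one factor $z_1-a_kz_0$ vanishes, and the derivative of the equation in $a_k$ is invertible.

For any $Y$ we define a functor from $\pl\times Y$ to $T_1\times Y$ by
$$\Phi_1=\co\big(\beta_*\alpha^*\to(\beta c)_*(\alpha c)^*\big)[m].$$
Put $P=(\pl)^n$, $T=T_1^n$, and $t=mn$. Applying $\Phi_1$ in each variable, we get $\Phi:D(P)\to D(T)$. The same formula defines $\Phi$ for $l$-adic complexes, over $\z[1/ml]$ or over a field.

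\begin{lem}\label{lphi}
1. $\Phi$ commutes with $R_l$. It commutes with $i^*$ and $i^!$, where $i$ denotes the embeddings of the fibres over a prime. It sends objects of weights $\le w$ to objects of weights $\le w+t$.

2. Over a field $k$ in which $ml$ is invertible, the $l$-adic $\Phi$ is perverse $t$-exact. If $Q\ne0$ is perverse, then $\Phi Q$ is non-zero at the generic point of $T_k$.

3. Over a finite field, $\Phi$ sends pure complexes of weight $w$ to pure complexes of weight $w+t$.
\end{lem}
\begin{proof}
Smooth inverse images and proper direct images commute with $R_l$, $i^*$, and $i^!$. On $l$-adic complexes we have $\Phi_1Q=\beta_!(\alpha^*Q\otimes\kk)[m]$, where $\kk=c_*\ql/\ql$. This is a direct summand of $(\beta c)_*(\alpha c)^*Q[m]$. Assertions 1 and 3 now follow from \cite{weil}.

For assertion 2 we may assume that $k$ is algebraically closed. The sheaf $\kk$ is the extension by zero of a lisse sheaf on the complement of the branch divisor. This complement is affine over $T_1$. So $\Phi_1$ is left $t$-exact, by Artin's theorem (\S4.1 of \cite{bbd}). Next, $\Phi_1$ is the sum of the non-trivial $\mu_m$-isotypic components of $(\beta c)_*(\alpha c)^*[m]$. So it commutes with Verdier duality up to a twist, and it is $t$-exact.

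By induction on $n$, it remains to show the following. If $Q\ne0$ is perverse on $\pl\times Y$, then $\Phi_1Q$ is non-zero somewhere over the generic point of $T_1$.

Let $\bar y$ be a geometric generic point of the image of the support of $Q$ in $Y$. Up to a shift, $Q$ restricts to a non-zero perverse sheaf $Q'$ on $\pl_{\bar y}$, say of generic rank $r$. The Grothendieck--Ogg--Shafarevich formula gives $\chi(Q')\ge-2r$, and $\chi(Q')>0$ if $r=0$. At the generic point of $T_1\times\bar y$, the $a_k$ avoid the singularities of $Q'$. Since $\kk$ is tame of generic rank $m-1$, the same formula gives
$$\chi(Q'\otimes\kk)=(m-1)\big(\chi(Q')+mr\big)>0.$$
So the stalk of $\Phi_1Q$ at this point is non-zero.
\end{proof}

\subsection{Purity of simple objects}\label{spur}

If $L$ has weight $a$, we say that $IC(x,L)$ is a simple object {\it of weight} $a+\delta(x)$.

\begin{theo}\label{tpur}
A simple object $A\in MM(S)$ of weight $w$ has weights $\le w$ and weights $\ge w$.
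\end{theo}
\begin{proof}
The dual $\dd A$ is simple of weight $-w$, so it suffices to prove the upper bound. We check it at a closed point of characteristic $p$. Choose $l\ne p$, and write $A=IC(x,L_0)$.

If $x$ has positive characteristic, we may assume that this characteristic is $p$. Then $R_lA$ is the intermediate extension of a pure perverse sheaf on an $\fp$-scheme. It is pure by Gabber's theorem (Corollary 5.3.2 of \cite{bbd}).

Let $x$ have characteristic $0$. Choose $m\ge3$ prime to $p$. Shrink $S$ around the closed point, embed it in $P=(\pl)^n$ over $\z[1/ml]$, and take the intermediate extension of $A$. So we may assume that $S=P$. Let $i$ denote the embeddings of the fibres $P_p$ and $T_p$. Since $A$ is simple and is not supported on $P_p$, we have
\begin{equation}\label{ei}
i^*A\in D(P_p)^{\le-1},\qquad i^!A\in D(P_p)^{\ge1}.
\end{equation}
Let $\eta$ and $\xi$ be the generic points of $T$ and of $T_p$. Thus $\delta(\eta)=t+1$ and $\delta(\xi)=t$. Put $F=R_l\Phi A$, and let $\ff$ be its cohomology sheaf in degree $-t-1$.

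{\it Step 1: the point $\eta$.} Lemma \ref{lphi}(2) over $\q$ shows that the functor $\eta^*\Phi[-t-1]:D(P)\to D(\eta)$ is $t$-exact. So $\eta^*\Phi A=L[t+1]$ with $L\in MM(\eta)$.

Let $u:U\to P$ be a dense open part of the support of $A$, so small that $u^*A$ has weights $\le w$. Then $A$ is a quotient of $H^0(u_!u^*A)$. Hence $L$ is a quotient of $H^{-t-1}(\eta^*\Phi u_!u^*A)$. The object $\Phi u_!u^*A$ has weights $\le w+t$. Therefore the constituents of $L$ have weights $\le w-1$.

{\it Step 2: monodromy invariants.} By Theorem \ref{tpoint}(1), there is a dense open $j:V\to T$, disjoint from $T_p$, with the following property. The sheaf $j^*\ff$ is an iterated extension of summands of sheaves $R^ag_*\ql(b)$, with $g$ smooth and projective and $a-2b\le w-1$.

Let $s\in T_p$ be a closed point. Since $T$ is open in an affine space, the lifts of $s$ to the Witt vectors of its residue field are Zariski dense in $T$. Choose a lift $\tilde s$ whose generic point lies in $V$.

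The geometric stalk of the non-derived $j_*j^*\ff$ at $s$ consists of the sections of $\ff$ over the preimage of $V$ in the strict henselization of $T$ at $s$. This preimage is connected, as $T$ is regular. So restriction to $\tilde s$ embeds the stalk in the inertia invariants of the generic fibre of $\tilde s^*\ff$, compatibly with Frobenius. Taking invariants is left exact. Hence Proposition \ref{psc}(3) shows that the stalk has weights $\le w-1$.

{\it Step 3: the point $\xi$.} The local ring of $T$ at $\xi$ is a discrete valuation ring. Let $I$ be its inertia group. We have a triangle
$$(i^!F)_{\bar\xi}\to F_{\bar\xi}\to R\Gamma(I,F_{\bar\eta}).$$
The last term lies in degrees $\ge-t-1$, by Step 1. Also $i^!F=\Phi R_li^!A$. So the first term lies in degrees $\ge-t+1$, by (\ref{ei}) and Lemma \ref{lphi}(2).

It follows that $F_{\bar\xi}$ lies in degrees $\ge-t-1$, and that $\ff\to j_*j^*\ff$ is injective at $\xi$. By constructibility it is injective on a dense open part of $T_p$. There $\ff$ has weights $\le w-1$, by Step 2.

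{\it Step 4: back to $P_p$.} We have $i^*F=\Phi R_li^*A$. By Lemma \ref{lphi}(2), a non-zero perverse cohomology sheaf of $R_li^*A$ in degree $a$ gives non-zero cohomology of $F_{\bar\xi}$ in degree $a-t$. So $a\ge-1$. Together with (\ref{ei}), this shows that $Q=R_li^*A[-1]$ is perverse. It is mixed, since realizations of motives are.

Let $Q'$ be a simple constituent of $Q$. It is pure of some weight $w'$ (Corollary 5.3.4 of \cite{bbd}). By Lemma \ref{lphi}(2,3), on a dense open part of $T_p$ the complex $\Phi Q'[-t]$ is a non-zero lisse subquotient of $i^*\ff$, pointwise pure of weight $w'$. Step 3 gives $w'\le w-1$. Thus $Q$ has weights $\le w-1$, and $i^*A$ has weights $\le w$.
\end{proof}

\subsection{The transversal weight structure}\label{sws}

Let $MM_a(S)$ consist of the direct sums of simple objects of weight $a$.

\begin{theo}\label{tws}
1. The objects of weights $\le0$ and the objects of weights $\ge0$ form a bounded weight structure on $D(S)$. It is transversal to the $t$-structure, and the objects of its heart are those of $\bigoplus_aMM_a(S)[-a]$.

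2. Each object of $MM(S)$ has a unique finite increasing filtration whose $a$-th factor lies in $MM_a(S)$. Morphisms respect these filtrations strictly.

3. The functors $f^*$ and $f_!$ preserve weights $\le0$, and $f_*$ and $f^!$ preserve weights $\ge0$. If $f:X\to S$ is proper and $A\in MM_a(X)$, then $f_*A\cong\bigoplus_iH^i(f_*A)[-i]$ and $H^i(f_*A)\in MM_{a+i}(S)$.

4. $\rho$ is weight-exact with respect to $\wchow$.
\end{theo}
\begin{proof}
Let $M$ have weights $\le0$, and let $N$ have weights $\ge1$. For $x\in S$, the group $\Hom(H^i(x^*M),H^j(x^!N)[i-j])$ is zero by Theorem \ref{tpoint}(4), applied with $a=i$ and $b=j+1$. Hence $\Hom(x^*M,x^!N)=0$, and Proposition \ref{psix}(3) gives
\begin{equation}\label{eo}
\Hom(M,N)=0.
\end{equation}
By Theorem \ref{tpur}, it follows that $\Hom(MM_a(S),MM_b(S)[s])=0$ for $s>a-b$. This group is also zero for $s<0$, and for $s=0$ and $a\ne b$. The $MM_a(S)$ are semisimple, and they generate $D(S)$ as a triangulated category.

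These are the hypotheses of Proposition 1.4.2(IV) of \cite{bon}. It yields a bounded weight structure $w$ with the stated heart, transversal to the $t$-structure with heart $MM(S)$. By Theorem \ref{tpur}, the objects of $D(S)_{w\le0}$ have weights $\le0$, and those of $D(S)_{w\ge0}$ have weights $\ge0$. The converse inclusions follow from (\ref{eo}), since each half of a weight structure is the orthogonal of the shifted other half. This proves assertion 1. Assertion 2 is a formal consequence of transversality (Proposition 1.4.2(II) of ibid.).

In assertion 3, the claim on $f^*$ and $f_!$ was noted in \S\ref{sphi}, and the claim on $f_*$ and $f^!$ is dual to it. For proper $f$ it follows that $f_*A[-a]$ lies in the heart of $w$, which gives the decomposition.

For regular $X$, the object $\q(n)[2n]$ has weights $\le0$ and $\ge0$, by Proposition \ref{pmot}(1). So $\rho$ sends the heart of $\wchow$ to the heart of $w$. As $\wchow$ is bounded, this proves assertion 4.
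\end{proof}

\section{Supplements}\label{ssup}

In \S\ref{scomp} we prove part 4 of the Main Theorem. Parts 1--3 are contained in Theorems \ref{tpoint}, \ref{tglue}, and \ref{tws}. In \S\ref{sell} we state some consequences for $l$-adic sheaves.

\subsection{Comparison with Voevodsky's motives}\label{scomp}

As in \cite{bon}, we say that the motivic $t$-structure exists on $\dmc(x)$ if the two classes of \S\ref{scell} form a $t$-structure.

\begin{pr}
$\rho$ is an equivalence for all $S$ if and only if the motivic $t$-structure exists on $\dmc(\q)$ and on every $\dmc(\fp)$. In this case the motivic $t$-structure on $\dmc(S)$ is transversal to $\wchow$, for every scheme $S$.
\end{pr}
\begin{proof}
The condition is necessary by Theorem \ref{tpoint}(1). Suppose that it holds. Then over a prime field $k$ the functor $H^0_l$ is exact and faithful on the heart. So $\Hom(\q,N)$ embeds in $H^0_l(N)$ for every $N\in\dmc(k)^{\ge0}$.

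Let $M\in\dmc(B)$ be coconnective, and let $\phi:\q\to M$ be killed by all the $R_l$. Then $\phi$ vanishes over $\q$. So it comes from morphisms $\phi_p:\q\to i_p^!M$, for $p$ in a finite set of primes. Choose $l$ outside this set.

Since $R_lM$ lies in degrees $\ge0$, we have $i_p^!M\in\dmc(\fp)^{\ge0}$. For the same reason, $\bigoplus_pH^0(\fp,i_p^!R_lM)$ embeds in $H^0(B[1/l],R_lM)$. So $H^0_l(\phi_p)=0$. Hence all the $\phi_p$ vanish, and $\phi=0$.

Applying this also to $M[-i]$ for $i>0$, we see that $\one$ lies in the heart of $\ee(B)$ and embeds in $H^0\Gamma$. Thus $\nn=\one$, and $\rho$ is an equivalence. The last claim follows from Theorem \ref{tws}(1,4).
\end{proof}

\subsection{Consequences for $l$-adic sheaves}\label{sell}

\begin{coro}
Assume (SC).

1. Let $S$ be of finite type over $\z[1/l]$, and let $M\in\dmc(S)$. The Chow-weight spectral sequence converging to the perverse cohomology of $R_lM$ degenerates at $E_2$. That is, Conjecture 2.5.3 of \cite{bon} holds for $S$.

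2. Let $(K_l)_l$ be a family of complexes obtained from the constant sheaves by one and the same sequence of the six operations, perverse truncations, and intermediate extensions. At any closed point $s$, the characteristic polynomial of Frobenius on each individual cohomology group of the stalk of $K_l$ has rational coefficients and does not depend on $l\ne\operatorname{char}s$.
\end{coro}
\begin{proof}
1. By Theorem \ref{tws}(4), this is the weight spectral sequence of $\rho M$ for the functor $R_l\circ H^0$. It degenerates by transversality (Proposition 1.4.2(II.1) of \cite{bon}).

2. We have $K_l=R_lK$ for a single object $K$ of some $D(S)$. By Theorem \ref{tpoint}(5), each $H^i(s^*K)$ is an object of $Mot(s)$. The traces of the powers of its Frobenius are computed in that category.
\end{proof}

\begin{rema}
Removing (SC) from the Main Theorem would settle two open problems. Part 3 implies that homological and numerical equivalence agree over finite fields. Theorem \ref{tpur} for rings of integers gives back the bound of Proposition \ref{psc}(3) for varieties over number fields, and this bound is a form of the weight--monodromy conjecture.
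\end{rema}

\end{document}
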